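\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{asump}{Assumption}[section]
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hs}{\mathcal{H}_s}
\newcommand{\p}{\partial}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Homogenization and conformally invariant transmission at the Dirac frequency in finite honeycomb crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

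\begin{document}
\maketitle

\begin{abstract}
In [H. Ammari, E. O. Hiltunen and S. Yu, arXiv:1812.06178], the envelopes of the Bloch eigenfunctions of an infinite bubbly honeycomb crystal are shown to satisfy a Dirac system. This paper treats a finite crystal with a curved boundary, through which waves enter and leave by an impedance condition. We assume that the Dirac frequency meets the band structure only at the two Dirac points, and we verify this for closely spaced circular bubbles. We prove norm resolvent convergence to a Dirac operator with an effective boundary condition. This condition is given by one complex impedance, which depends only on the normal direction and is determined by a half-plane cell problem. We then prove that the total transmission between two boundary arcs has a finite, positive limit as the number of cells tends to infinity. At the Dirac frequency, and in any simply connected domain, the limit is an explicit conformally invariant integral. For a slab it gives the pseudo-diffusive $1/L$ law predicted in the physics literature.
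\end{abstract}

\noindent\textbf{Mathematics Subject Classification.} 35B27, 35J05, 35P05.

\noindent\textbf{Keywords.} Honeycomb lattice, Dirac cone, bubble, high-frequency homogenization, boundary layer, effective boundary condition, pseudo-diffusive transmission.

\section{Introduction}

Near a Dirac point, the envelope of a wave varies slowly although the wave itself oscillates on the scale of the lattice. This is the mechanism behind the near-zero effective index of honeycomb metamaterials. A device, however, is finite, and one measures the waves that cross its boundary. An effective description therefore needs a boundary condition as well as an equation.

Infinite crystals are well understood. Dirac cones and the associated wave-packet dynamics were established for Schr\"odinger operators in \cite{FW12,FW14}. For bubbly crystals, the cone was found in \cite{AFHLY}, the Dirac system for the envelopes of Bloch modes in \cite{AHY}, and the wave-packet dynamics in \cite{AFJ}. Threefold Dirac points at the centre of the Brillouin zone are treated in \cite{AFL}. In \cite{AW}, a resolvent expansion is proved for a weak, slowly varying domain wall along an irrational line. None of these works involves a boundary. Wave propagation through near-zero materials is left as a problem at the end of \cite{AHY}, where low transmittance is also noted as a drawback of cones away from the centre of the zone.

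For finite samples there are precise physical predictions. At the Dirac point, the transmission through a slab of thickness $L$ should decay like $1/L$ \cite{Kat,TTTRB,SBB}, and for ideal contacts it should be conformally invariant \cite{KG,RRW}. These computations take the Dirac equation as given and postulate the matching at the boundary. In \cite{SBB}, for instance, the interface is described by undetermined parameters. Boundary conditions for the nearest-neighbour model with a periodic edge are computed in \cite{AB}. We know of no derivation of such a condition from a continuum wave equation.

Boundary layers in curved domains have been analysed in low-frequency homogenization \cite{GM,Pr,AKMP}, where the equation is coercive. At frequencies of the order of the inverse period, coercivity is lost and the boundary can produce spectrum of its own \cite{AC1}. At a Dirac point the limit equation is moreover of first order, so the boundary layer affects the solution at leading order in the whole domain.

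In this paper, we homogenize the Helmholtz equation near the Dirac frequency in a smooth bounded domain with an impedance boundary. The coefficients need only be bounded and measurable. The normal must be irrational almost everywhere, but no convexity or Diophantine condition is required. Theorem \ref{thm:main} gives convergence of the resolvent in norm, and of the resonances, to those of a Dirac operator with the boundary condition \eqref{eq:bc}. Theorem \ref{thm:trans} shows that the transmission eigenvalues and their sum converge. Thus only a bounded number of channels effectively cross the crystal, however large it is. Theorem \ref{thm:formula} computes the limit at the Dirac frequency in terms of the Riemann map and the phase of the effective impedance.

We borrow the lifting of an irrational half-plane to a periodic problem from \cite{GM}, two-scale convergence for boundary layers from \cite{AC2}, and the fibrewise approximation of resolvents from \cite{BS}. The main new step is Proposition \ref{prop:stab}, in which the power lost through the boundary, combined with the $L^2$ bound for the Cauchy integral, replaces coercivity.

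The material is arranged as follows. Section \ref{sec:setup} formulates the problem and verifies the spectral assumption for bubbly crystals. Section \ref{sec:est} contains the uniform estimates. In Section \ref{sec:hom}, we construct the effective boundary condition and prove the homogenization theorem. Section \ref{sec:trans} is devoted to transmission, and Section \ref{sec:concl} lists what remains open.

\section{Problem statement and preliminaries}\label{sec:setup}

\subsection{Problem formulation}

Let $\Lambda$ be the hexagonal lattice, with unit cell $Y$ and dual lattice $\Lambda^*$. Let $\pm\alpha^*$ be the two inequivalent corners of the Brillouin zone, so that $3\alpha^*\in\Lambda^*$ and $2\alpha^*\notin\Lambda^*$. The inverse density $a$ and the inverse bulk modulus $m$ are $\Lambda$-periodic, measurable, and bounded between positive constants. A Bloch eigenvalue at $\alpha$ is a number $E$ for which $-\nabla\cdot a\nabla u=Emu$ has a non-zero $\alpha$-quasi-periodic solution.

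\begin{asump}\label{as:cone}
There is a number $E_*$ which is a Bloch eigenvalue only for $\alpha\in\pm\alpha^*+\Lambda^*$. At $\alpha^*$ it is double, and the two nearby eigenvalues at $\alpha^*+q$ are $E_*\pm v|q|+o(|q|)$, with $v>0$.
\end{asump}

This is a Dirac cone together with the omnidirectional no-fold condition of \cite{AW}. Let $\Omega\subset\R^2$ be a bounded, connected, smooth domain with outer normal $\nu$. A direction is \emph{rational} if it is parallel to a non-zero vector of $\Lambda^*$.

\begin{asump}\label{as:dom}
The normal $\nu(x)$ is irrational for almost every $x\in\p\Omega$.
\end{asump}

Every strictly convex or analytic domain satisfies this. So does every smooth domain after all but countably many rotations.

We fill $\Omega$ with the crystal scaled by a small factor $s$, and write $a_s=a(\cdot/s)$, $m_s=m(\cdot/s)$. Fix $\eta>0$. The problem is
\begin{equation}\label{eq:bvp}
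\left\{\begin{array}{ll}
\nabla\cdot a_s\nabla u+\omega^2m_su=-s^{-1}m_sf&\text{in }\Omega,\\[2pt]
s\,a_s\p_\nu u-\iu\eta u=g&\text{on }\p\Omega,
\end{array}\right.
\qquad s^2\omega^2=E_*+sz.
\end{equation}
Here $z$ measures the distance to the Dirac frequency. Put
\[
\mathfrak a_s^z(u,w)=\int_\Omega\Big(s\,a_s\nabla u\cdot\nabla\bar w-(s^{-1}E_*+z)m_su\bar w\Big)-\iu\eta\int_{\p\Omega}u\bar w .
\]
For an antilinear functional $F$ on $H^1(\Omega)$, let $u=R_s(z)F$ solve $\mathfrak a_s^z(u,\cdot)=F$. We identify $f$ with $w\mapsto(f,w)=\int f\bar w$, and write $\gamma$ for the trace. Then \eqref{eq:bvp} corresponds to $F=m_sf+\gamma^*g$. For fixed $s$ the problem is Fredholm of index zero, and it is uniquely solvable for $\Im z>0$. The poles of $R_s$ are the \emph{resonances}. Since $\mathfrak a^z_s(u,w)=\mathfrak a^z_s(\bar w,\bar u)$, the adjoint problem is the complex conjugate one.

Let $d$ be the signed distance to $\p\Omega$, negative inside. Put $\Sigma_t=\{d=t\}$ and $\N_r=\{|d|<r\}$, and fix $t_0>0$ such that $d$ is smooth on $\N_{2t_0}$. We write $\|\cdot\|$ for $L^2$ norms and $\|\cdot\|_\p$ for the norm of $L^2(\p\Omega)$. We set
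\[
\|u\|_{s,O}^2=\int_O|u|^2+s^2|\nabla u|^2,\qquad [u]_s=s^{-1/2}\|u\|_{s,\Omega\cap\N_s},\qquad \|u\|_{X_s}=\|u\|_{s,\Omega}+[u]_s .
\]
The space $\Hs$ is $H^1(\Omega)$ with the norm $\|\cdot\|_{s,\Omega}$, and $\Hs'$ is its antidual. The trace inequality reads $\|u\|_\p\le C[u]_s$. Throughout, $s$ is small and constants do not depend on it.

\subsection{The Dirac operator}

Let $\langle\cdot\rangle$ be the mean over $\T=\R^2/3\Lambda$. Let $\Phi_1,\Phi_2$ be Bloch modes at $(\alpha^*,E_*)$ with $\langle m\bar\Phi_j\Phi_k\rangle=\delta_{jk}$. Form the row vector
\[
\Phi=(\Phi^+,\Phi^-)=(\Phi_1,\Phi_2,\bar\Phi_1,\bar\Phi_2).
\]
It belongs to $H^1(\T)$, it is bounded by De Giorgi's theorem, and $\langle m\Phi^*\Phi\rangle=I$. For $q\in\R^2$ define the Hermitian matrix
\[
M_q=-\iu\big\langle a\big(\Phi^*(q\cdot\nabla\Phi)-(q\cdot\nabla\Phi)^*\Phi\big)\big\rangle .
\]
Since $2\alpha^*\notin\Lambda^*$, it is block diagonal: $M_q=M_q^+\oplus M_q^-$, with $M_q^-=-\overline{M_q^+}$. By first-order perturbation theory, $M_q^+$ has the eigenvalues $\pm v|q|$. Hence $M^+_{e_1}$ and $M^+_{e_2}$ are traceless and anticommute. Identifying $\R^2$ with $\C$, we may therefore choose $\Phi_1,\Phi_2$ so that
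\[
M_q^+=v\begin{pmatrix}0&\bar q\\ q&0\end{pmatrix}.
\]
The Dirac operator is $\D=-\iu(M_{e_1}\p_1+M_{e_2}\p_2)$, acting on $\psi=(\psi^+,\psi^-)\in\C^4$. It satisfies $\D^2=-v^2\Delta$ and commutes with the conjugation $\mathcal C(\psi^+,\psi^-)=(\overline{\psi^-},\overline{\psi^+})$. Note that $\overline{\Phi\psi}=\Phi\,\mathcal C\psi$. The equation $\D\psi=0$ says that $\psi_1,\bar\psi_2,\bar\psi_3,\psi_4$ are holomorphic. Let
\[
\mathcal E=\Big\{\psi\in L^2(\Omega)^4:\ \D\psi\in L^2(\Omega)^4,\ \sup_{-t_0<t<0}\|\psi\|_{L^2(\Sigma_t)}<\infty\Big\}.
\]
Subtracting from $\psi\in\mathcal E$ an $H^1$ function with the same image under $\D$ leaves holomorphic and antiholomorphic functions of the Smirnov class $E^2(\Omega)$. So $\psi|_{\Sigma_t}$ converges in $L^2$ to a trace as $t\uparrow0$ \cite[Chapter 10]{Du}, and
\begin{equation}\label{eq:green}
(\D\psi,\phi)-(\psi,\D\phi)=-\iu\int_{\p\Omega}\phi^*M_\nu\psi,\qquad\psi,\phi\in\mathcal E.
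\end{equation}
Suppose that $(\D-z)\psi=0$ near a boundary arc on which the trace vanishes. Then the extension of $\psi$ by zero across the arc is a solution, hence analytic, hence zero near the arc. We refer to this as unique continuation.

\begin{lemma}\label{lem:cauchy}
Let $\mu_1,\mu_2\in L^2(\R^2)^4$, with $\mu_2$ supported in $\overline{\N_{3s}}$. Then $\psi=(\D-\iu)^{-1}(\mu_1+\mu_2)$ satisfies
\[
\|\psi\|_*:=\|\psi\|_{H^{1/4}(\R^2)}+\sup_{|t|\le t_0}\|\psi\|_{L^2(\Sigma_t)}\le C\big(\|\mu_1\|+s^{1/2}\|\mu_2\|\big).
\]
\end{lemma}
\begin{proof}
The operator $(\D-\iu)^{-1}$ gains one derivative, which settles $\mu_1$. The function $\mu_2$ is a superposition of densities $h_{t'}$ on the curves $\Sigma_{t'}$, with $\int\|h_{t'}\|\,dt'\le Cs^{1/2}\|\mu_2\|$. By the trace theorem, each such layer has $H^{-3/4}$ norm at most $C\|h_{t'}\|$. On bounded sets, the entries of the kernel of $(\D-\iu)^{-1}=(\D+\iu)(1-v^2\Delta)^{-1}$ are multiples of $1/x$ or $1/\bar x$, up to $O(1+|\log|x||)$. The nontangential maximal function of the Cauchy integral is bounded on $L^2$ of a Lipschitz curve \cite{CMM}, and the remainder is handled by Schur's test. So the kernel maps $L^2(\Sigma_{t'})$ to $L^2(\Sigma_t)$ uniformly for $t\ne t'$. Minkowski's inequality finishes the proof.
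\end{proof}

\subsection{Dirac cone dispersion in bubbly crystals}

In a bubbly honeycomb crystal, $Y$ contains a pair of bubbles $D=D_1\cup D_2$ with the symmetries of \cite[Section 2.1]{AHY}. The wave speeds $v_b$ in the bubbles and $v_0$ in the liquid are fixed, and $\delta$ is the density of the bubbles divided by that of the liquid. The capacitance matrix $C^\alpha$ is the Hermitian matrix whose quadratic form at $\xi\in\C^2$ is the minimum of $\int_{Y\setminus D}|\nabla u|^2$ over $\alpha$-quasi-periodic $u$ with $u=\xi_j$ on $D_j$.

We use the following result of \cite{AFHLY}, restated in \cite[Theorem 2.1]{AHY}. One has $C^{\alpha^*}=c_*I$, and for small $\delta$ the first two band functions satisfy
\begin{equation}\label{eq:cone}
\omega_{1,2}^\alpha=\omega^*\mp\lambda|\alpha-\alpha^*|\big(1+O(|\alpha-\alpha^*|)\big),\qquad\omega^*=v_b\sqrt{\delta c_*/|D_1|}+O(\delta).
\end{equation}
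Here $\lambda>0$, and the first error term is uniform in $\delta$.

\begin{proposition}\label{prop:bubbles}
If $C^\alpha-c_*I$ is invertible for all $\alpha\notin\pm\alpha^*+\Lambda^*$, then Assumption \ref{as:cone} holds with $E_*=(\omega^*)^2$ for every sufficiently small $\delta$. This is the case for circular bubbles whenever the gap between neighbours is small enough.
\end{proposition}
\begin{proof}
The Rayleigh quotient for $\omega^2/\delta$ is
\[
\Big(\delta^{-1}\int_D|\nabla u|^2+\int_{Y\setminus D}|\nabla u|^2\Big)\Big/\Big(v_b^{-2}\int_D|u|^2+\delta v_0^{-2}\int_{Y\setminus D}|u|^2\Big).
\]
Poincar\'e's inequality, for functions with zero mean on each $D_j$, shows that $\omega_3^\alpha$ is bounded below uniformly in $\alpha$ and $\delta$. So only two bands matter.

Suppose that $\delta_n\to0$ and that $\omega^*$ is a Bloch frequency at $\alpha_n\notin\pm\alpha^*+\Lambda^*$, with $\alpha_n\to\alpha$. Normalize the eigenfunctions so that the denominator is $1$. They are bounded in $H^1(Y)$, and a subsequence converges weakly to a function taking constant values $\xi\neq0$ on the bubbles. Testing with functions that are constant on each bubble gives $C^\alpha\xi=c_*\xi$. Hence $\alpha\in\pm\alpha^*+\Lambda^*$, which contradicts \eqref{eq:cone} for large $n$.

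Now let the bubbles be discs with gap $\epsilon$. Label all bubbles by their centres $x_j$, and extend $\xi$ quasi-periodically. The quadratic form of $C^\alpha$ is $\sum c_{jk}|\xi_j-\xi_k|^2$, summed over pairs modulo $\Lambda$, and $c_{jk}\ge0$ by the maximum principle. Let $P^\alpha$ be the matrix of $\sum|\xi_j-\xi_k|^2$, summed over nearest neighbours only. Its diagonal entries are $3$, and its off-diagonal entries have modulus
\[
|1+e^{\iu\alpha\cdot l_1}+e^{\iu\alpha\cdot l_2}|\ge c\operatorname{dist}(\alpha,\pm\alpha^*+\Lambda^*),
\]
where $l_1,l_2$ are generators of $\Lambda$ at an angle $\pi/3$. They vanish at $\pm\alpha^*$.

We use the classical neck estimate (see \cite{Ke}). Between neighbours take the neck $|y|<r_0$, where $y$ is the coordinate transverse to the bond and $r_0$ is a quarter of the radius. Its width is $h(y)\asymp\epsilon+y^2$, so $g_\epsilon=\int dy/h\to\infty$. The Cauchy--Schwarz inequality across the necks gives $C^\alpha\ge g_\epsilon P^\alpha$. For an upper bound, interpolate linearly across each neck. Since $h'^2\le Ch$, this costs at most $(g_\epsilon+C)|\xi_j-\xi_k|^2$. Then extend to each remaining cavity with Lipschitz constant $C\sum|\xi_j-\xi_k|$, summed over its six necks. This gives
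\[
g_\epsilon P^\alpha\le C^\alpha\le(g_\epsilon+C)P^\alpha,
\]
uniformly in $\epsilon$. Taking Fourier coefficients in $\alpha$, we find that the nearest-neighbour coefficient is $c_0=g_\epsilon+O(1)$. Next take $\xi_j=e^{\iu\alpha\cdot x_j}$ and let $\alpha\to0$. Fatou's lemma gives $\sum c_{jk}|x_j-x_k|^2\le C$ over all the other pairs. So $C^\alpha-c_0P^\alpha$ is Lipschitz in $\alpha$, uniformly in $\epsilon$, and
\[
C^\alpha-c_*I=c_0(P^\alpha-3I)+O\big(\operatorname{dist}(\alpha,\pm\alpha^*+\Lambda^*)\big).
\]
Once $c_0$ is large, this matrix is invertible away from $\pm\alpha^*+\Lambda^*$.
\end{proof}

\begin{remark}
In what follows, $E_*m$ may be replaced by any real, bounded, periodic function without changing the proofs. The results therefore also apply to honeycomb Schr\"odinger operators. For these, Assumption \ref{as:cone} holds in the strong binding regime \cite{FLW}; see \cite{AW}.
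\end{remark}

\section{Wave fields near the Dirac frequency}\label{sec:est}

\subsection{Asymptotic behaviour of the resolvent in the plane}

Fix a real, even $\varrho\in C_c^\infty(B_1)$ with integral $1$, and put $\varrho_s=s^{-2}\varrho(\cdot/s)$. The wave with envelope $\psi$ is
\[
J_s\psi(x)=\Phi(x/s)\,(\varrho_s*\psi)(x).
\]
Envelopes given on $\Omega$ are extended by zero. The adjoint is defined by $(J_s^*F,\phi)=F(J_s\phi)$. Both $|\varrho_s*\psi|$ and $s|\nabla\varrho_s*\psi|$ are bounded by a constant times the quadratic mean of $\psi$ over $B_s(x)$. Hence, for every set $O$,
\begin{equation}\label{eq:J}
\|J_s\psi\|_{s,O}\le C\|\psi\|_{L^2(O+B_s)}.
\end{equation}
For $\psi,\phi\in L^2(\Omega)^4$ and $\chi\in C(\overline\Omega)$ we have
\begin{equation}\label{eq:mean}
(m_sJ_s\psi,\chi J_s\phi)\to(\psi,\chi\phi)\quad\text{as }s\to0.
\end{equation}
This is periodic averaging for smooth envelopes, and it extends by \eqref{eq:J}.

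Let $\mathfrak b_s$ be the volume integral in $\mathfrak a_s^{\iu}$, taken over $\R^2$. Let $\mathcal G_sF\in H^1(\R^2)$ solve $\mathfrak b_s(\mathcal G_sF,\cdot)=F$.

\begin{lemma}\label{lem:plane}
With the norm $\|\cdot\|_{s,\R^2}$ on $H^1(\R^2)$ and the dual norm on $H^{-1}(\R^2)$,
\[
\big\|\mathcal G_s-J_s(\D-\iu)^{-1}J_s^*\big\|_{H^{-1}\to H^1}\le Cs.
\]
\end{lemma}
\begin{proof}
After the change of variables $x=sy$, the claim is that
\[
\big(-\nabla\cdot a\nabla-(E_*+\iu s)m\big)^{-1}-J_1(\D-\iu s)^{-1}J_1^*
\]
is bounded from $H^{-1}$ to $H^1$, uniformly in $s$. Both terms commute with lattice translations, so we work in a Floquet fibre $\alpha$. There the second term is
\[
F\mapsto\sum_\pm\ \sum_{q\in\alpha\mp\alpha^*+\Lambda^*}\hat\varrho(q)^2\,e^{\iu q\cdot y}\Phi^\pm\,(M_q^\pm-\iu s)^{-1}\big\langle(e^{\iu q\cdot y}\Phi^\pm)^*F\big\rangle .
\]
We have $\|(M_q^\pm-\iu s)^{-1}\|=(v^2|q|^2+s^2)^{-1/2}$, and $\hat\varrho$ decays rapidly. So, for any fixed $q_0>0$, the terms with $|q|\ge q_0$ have a bounded sum. If $\alpha$ is at distance at least $q_0$ from $\pm\alpha^*+\Lambda^*$, the first term is bounded as well, by Assumption \ref{as:cone} and compactness.

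Let $\alpha=\pm\alpha^*+q$ with $|q|<q_0$, and put $\epsilon=|q|+s$. Conjugate by $e^{\iu q\cdot y}$. Split the $\pm\alpha^*$-quasi-periodic $H^1$ functions into the span of $\Phi^\pm$ and its $m$-orthogonal complement. The operator to be inverted becomes
\[
\begin{pmatrix}M_q^\pm-\iu s+O(\epsilon^2)&O(\epsilon)\\ O(\epsilon)&A_\perp+O(\epsilon)\end{pmatrix},
\]
where $A_\perp$ is a fixed isomorphism from the complement to its antidual. For small $q_0$, the Schur complement $M_q^\pm-\iu s+O(\epsilon^2)$ has the inverse $(M^\pm_q-\iu s)^{-1}+O(1)$. The other three blocks of the inverse are $O(1)$. Since $\hat\varrho(q)^2=1+O(|q|)$, the singular parts cancel.
\end{proof}

\begin{lemma}\label{lem:layer}
Suppose that $|F(w)|\le N\big(\|w\|_{s,\R^2}+s^{-1/2}\|w\|_{s,\N_{2s}}\big)$ for all $w\in H^1(\R^2)$. Then $\mathcal G_sF=J_s\psi+r$, where
\[
\psi=(\D-\iu)^{-1}J_s^*F,\qquad\|\psi\|_*\le CN,\qquad\|r\|_{s,\R^2}\le Cs^{1/2}N.
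\]
Moreover, $\|\mathcal G_sF\|_{s,\R^2}+s^{-1/2}\|\mathcal G_sF\|_{s,\N_{Ts}}\le C_TN$ for each fixed $T$.
\end{lemma}
\begin{proof}
The dual norm of $F$ is at most $Cs^{-1/2}N$, so Lemma \ref{lem:plane} bounds $r$. By \eqref{eq:J}, the $L^2$ norm of $J_s^*F$ is at most $Cs^{-1/2}N$ on $\N_{3s}$ and at most $CN$ outside. Lemma \ref{lem:cauchy} then bounds $\psi$. The last estimate follows from \eqref{eq:J} and $\|\psi\|_{L^2(\N_{(T+1)s})}\le C_Ts^{1/2}\|\psi\|_*$.
\end{proof}

\subsection{Uniform estimates up to the boundary}

\begin{proposition}\label{prop:stab}
Let $|F(w)|\le N\|w\|_{X_s}$ for all $w\in H^1(\Omega)$, and let $u=R_s(\iu)F$. Then $\|u\|_{X_s}\le CN$. Moreover, there is $\psi\in H^1(\R^2)^4$, depending linearly on $F$, such that
\begin{equation}\label{eq:dec}
u=J_s\psi+r\ \text{ in }\Omega,\qquad\|\psi\|_*\le CN,\qquad\|r\|_{s,\Omega}\le Cs^{1/2}N,
\end{equation}
and $(\D-\iu)\psi=J_s^*F$ in $\{d<-s\}$. Replacing $\psi$ by $1_\Omega\psi$ changes $J_s\psi$ by $O(s^{1/2}N)$ in $\Hs$.
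\end{proposition}
\begin{proof}
The imaginary part of $\mathfrak a_s^{\iu}(u,u)=F(u)$, and $s$ times its real part, give
\begin{equation}\label{eq:energy}
\|u\|_{s,\Omega}^2+\|u\|_\p^2\le CN\|u\|_{X_s}.
\end{equation}
Next test with $\theta^2u$, where $\theta=1$ on $\N_s$, $\theta=0$ outside $\N_{2s}$ and $s|\nabla\theta|\le C$. Taking the real part, we obtain
\begin{equation}\label{eq:cacc}
[u]_s^2\le CA^2+CN\|u\|_{X_s},\qquad A:=s^{-1/2}\|u\|_{L^2(\Omega\cap\N_{2s})}.
\end{equation}

We estimate $A$ by duality. For $0<h\le1$, extend $u$ to $\tilde u\in H^1(\R^2)$ by reflecting along the normals and multiplying by $(1-d/(hs))_+$ outside $\Omega$. Integration along the normals gives
\[
\|u\|^2_{L^2(\Omega\cap\N_{hs})}\le Chs\|u\|_\p^2+Ch^2s^2\|\nabla u\|^2_{L^2(\Omega\cap\N_s)}.
\]
Therefore $s^{-1/2}\|\tilde u\|_{s,\R^2\setminus\Omega}\le C(h^{-1/2}\|u\|_\p+[u]_s)$. The functional $\tilde F=\mathfrak b_s(\tilde u,\cdot)$ is the sum of $F$, of $\iu\eta\gamma^*\gamma u$, and of the part of $\mathfrak b_s(\tilde u,\cdot)$ outside $\Omega$. Hence
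\begin{equation}\label{eq:Ft}
|\tilde F(w)-F(w)|\le C\|u\|_\p[w]_s+C\big(h^{-1/2}\|u\|_\p+[u]_s\big)\,s^{-1/2}\|w\|_{s,\N_{hs}}.
\end{equation}

Let $k=s^{-1}1_{\Omega\cap\N_{2s}}u$, so that $\|k\|=s^{-1/2}A$. Let $w=\overline{\mathcal G_s\bar k}$. Then $\mathfrak b_s(\cdot,w)=(\cdot,k)$, so $\tilde F(w)=A^2$. By Lemma \ref{lem:layer},
\[
\|w\|_{s,\R^2}+s^{-1/2}\|w\|_{s,\N_{4s}}\le CA.
\]
In addition, $|s^2\nabla\cdot a_s\nabla w|\le C|w|+s|k|$. By the interior estimate of Meyers \cite{Me}, there is $p>2$ such that the $L^p$ mean of $|w|+s|\nabla w|$ on a disc of radius $2s$ is bounded by $C$ times the $L^2$ mean of $|w|+s|\nabla w|+s|k|$ on the doubled disc. Cover $\N_s$ with bounded overlap by such discs centred on $\p\Omega$. The set $\N_{hs}$ occupies a fraction at most $Ch$ of each. With $\vartheta=1/2-1/p$, H\"older's inequality gives
\[
\|w\|_{s,\N_{hs}}\le Ch^\vartheta\big(\|w\|_{s,\N_{4s}}+s\|k\|\big)\le Ch^\vartheta s^{1/2}A.
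\]
It now follows from \eqref{eq:Ft} that
\[
A\le C\big(N+h^{-1/2}\|u\|_\p+h^\vartheta[u]_s\big).
\]
Insert this in \eqref{eq:cacc}, and fix $h$ so small that the last term is absorbed. Together with \eqref{eq:energy}, this yields $\|u\|_{X_s}^2\le CN^2+CN\|u\|_{X_s}$, which is the first claim.

Now take $h=1$. By \eqref{eq:Ft}, Lemma \ref{lem:layer} applies to $\tilde u=\mathcal G_s\tilde F$ and gives \eqref{eq:dec}, with $\psi=(\D-\iu)^{-1}J_s^*\tilde F$. The equation for $\psi$ holds because $\tilde F-F$ vanishes on functions supported in $\Omega$. The last claim follows from \eqref{eq:J} and $\|\psi\|_{L^2(\N_s)}\le Cs^{1/2}N$.
\end{proof}

\section{Homogenization near the Dirac frequency}\label{sec:hom}

\subsection{The half-plane cell problem}

Fix a unit vector $\nu$. For functions of $(y,t)\in\T\times(-\infty,0)$, put $\nabla_\nu=\nabla_y+\nu\p_t$. Let $\mathcal V_\nu$ consist of those $U$ for which $U$ and $\nabla_\nu U$ lie in $L^2(\T\times(-T,0))$ for all $T$. Smooth functions are dense, by translation and mollification. For smooth $U$ we have $\p_t\langle|U|^2\rangle=2\Re\langle\bar U\,\nu\cdot\nabla_\nu U\rangle$, so every $U\in\mathcal V_\nu$ has a trace $U(0)\in L^2(\T)$.

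We say that $U\in\mathcal V_\nu$ has \emph{conormal derivative} $B\in L^2(\T)$ if
\begin{equation}\label{eq:cell}
\int_{-\infty}^0\big\langle a\nabla_\nu U\cdot\overline{\nabla_\nu\Xi}-E_*mU\bar\Xi\big\rangle\,dt=\big\langle B\,\overline{\Xi(0)}\big\rangle
\end{equation}
for all $\Xi\in\mathcal V_\nu$ with bounded support. The \emph{cell problem} is \eqref{eq:cell} with $B=\iu\eta U(0)$. It encodes the impedance problem in all the half-planes $\{y\cdot\nu<b\}$ at once, through $u(y)=U(y,y\cdot\nu-b)$. We say that $U$ has the \emph{tail} $c\in\C^4$ if
\[
\frac1T\int_{-T}^0\langle|U-\Phi c|^2\rangle\,dt\to0\quad\text{as }T\to\infty.
\]
Let $\mathcal B(\nu)\subset\C^4$ be the space of tails of solutions of the cell problem. Translation by $l\in\Lambda$ preserves solutions and multiplies $c^\pm$ by $e^{\pm\iu\alpha^*\cdot l}$. Hence $\mathcal B(\nu)=\mathcal B^+(\nu)\oplus\mathcal B^-(\nu)$.

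\begin{lemma}\label{lem:cell}
There is $\epsilon_0>0$, independent of $\nu$, such that
\[
c^*M_\nu c\ge\epsilon_0|c|^2\quad\text{and}\quad(\mathcal Cc')^*M_\nu c=0\qquad\text{for all }c,c'\in\mathcal B(\nu).
\]
\end{lemma}
\begin{proof}
Let $U_1,U_2$ have conormal derivatives $B_1,B_2$ and tails $c_1,c_2$. Caccioppoli's inequality for $U_j-\Phi c_j$ gives
\[
\frac1T\int_{-2T}^{-T}\langle|\nabla_\nu(U_j-\Phi c_j)|^2\rangle\,dt\to0 .
\]
Let $\theta(t)$ vanish for $t<-2T$, equal $1$ for $t>-T$, and be linear in between. Test the equation for $U_1$ with $\theta U_2$, and subtract the conjugate of the equation for $U_2$ tested with $\theta U_1$. This gives
\[
\frac1T\int_{-2T}^{-T}\big\langle a\,\nu\cdot(\bar U_2\nabla_\nu U_1-U_1\overline{\nabla_\nu U_2})\big\rangle\,dt=\big\langle B_1\overline{U_2(0)}-U_1(0)\bar B_2\big\rangle .
\]
The left side tends to $\iu c_2^*M_\nu c_1$.

Let $U_1=U$ solve the cell problem with tail $c$. The choice $U_2=U$ gives $c^*M_\nu c=2\eta\langle|U(0)|^2\rangle$. Each entry $\Phi_j$ of $\Phi$ has conormal derivative $a\nu\cdot\nabla\Phi_j\in L^2(\T)$, and the choice $U_2=\Phi_j$ gives
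\[
v|c|=|M_\nu c|\le C\langle|U(0)|^2\rangle^{1/2}.
\]
These two facts prove the inequality. Finally, let $U_2$ be the conjugate of a solution with tail $c'$. Then $c_2=\mathcal Cc'$ and $B_2=-\iu\eta U_2(0)$, so the right side vanishes.
\end{proof}

\subsection{The boundary layer limit}

For $x$ near $\p\Omega$, let $x'$ be the nearest boundary point. A \emph{test function} is a finite sum $\Xi$ of products $\xi(x',t)b(y)$, with $\xi\in C_c(\p\Omega\times\R)$ and $b\in L^2(\T)$. We write $\Xi_s(x)=\Xi(x',d(x)/s,x/s)$.

\begin{lemma}\label{lem:two}
Suppose that $s^{-1}\|w_s\|^2_{L^2(\Omega\cap\N_{Ts})}$ stays bounded as $s\to0$, for each $T$. Then there are a subsequence and a function $W(x',t,y)$ such that, for all test functions,
\[
\frac1s\int_\Omega w_s\overline{\Xi_s}\to\int_{\p\Omega}\int_{-\infty}^0\langle W\bar\Xi\rangle .
\]
Moreover, $\int_{\p\Omega}\int_{-T}^0\langle|W|^2\rangle\le\limsup s^{-1}\|w_s\|^2_{L^2(\Omega\cap\N_{Ts})}$. We call $W$ the layer limit of $w_s$.
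\end{lemma}
\begin{proof}
We first show that, for $b\in L^1(\T)$,
\[
\frac1s\int_\Omega\xi(x',d/s)\,b(x/s)\,dx\to\langle b\rangle\int_{\p\Omega}\int_{-\infty}^0\xi .
\]
The support meets $O(1/s)$ cells, so the left side is bounded by $C\langle|b|\rangle$. It therefore suffices to take $b=e^{\iu k\cdot y}$ with $k\in\frac13\Lambda^*$. The case $k=0$ is clear. If $k\ne0$, then by Assumption \ref{as:dom} the function $x'\mapsto k\cdot x'$ has non-zero derivative almost everywhere on $\p\Omega$. The image of arc length under it is thus absolutely continuous. In normal coordinates, the Riemann--Lebesgue lemma then gives the limit $0$.

Consequently $s^{-1}\|\Xi_s\|^2_{L^2(\Omega)}\to\int_{\p\Omega}\int_{-\infty}^0\langle|\Xi|^2\rangle$. The lemma follows from the Cauchy--Schwarz inequality, a diagonal argument and the Riesz representation theorem.
\end{proof}

\begin{proposition}\label{prop:compact}
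Let $s\to0$, let $F_s$ be bounded in $\Hs'$, and let $u_s=R_s(\iu)F_s$. Along a subsequence, $J_s^*F_s\rightharpoonup f$ in $L^2(\Omega)^4$ and $\|u_s-J_s\psi\|_{s,\Omega}\to0$, where $\psi\in\mathcal E$ satisfies
\[
(\D-\iu)\psi=f,\qquad\psi(x)\in\mathcal B(\nu(x))\ \text{ for almost every }x\in\p\Omega.
\]
Moreover, $\|\psi\|_{H^{1/4}(\Omega)}\le C\sup_s\|F_s\|_{\Hs'}$.
\end{proposition}
\begin{proof}
Write $u_s=J_s\psi_s+r_s$ as in \eqref{eq:dec}. By Rellich's theorem we may assume that $\psi_s\to\psi$ in $L^2(\Omega)^4$, and also that $J_s^*F_s\rightharpoonup f$. By interior regularity, $\psi_s$ converges weakly in $H^1_{\rm loc}(\Omega)$, so the bounds in \eqref{eq:dec} pass to $\psi$. This proves everything except the boundary condition.

Put $\tilde\psi_s=\varrho_s*\psi_s$. By \eqref{eq:dec} and \eqref{eq:J}, Lemma \ref{lem:two} applies to $u_s$, $s\nabla u_s$, $\tilde\psi_s$ and $r_s$. Let $U$, $\Psi$ and $U_r$ be the layer limits of $u_s$, $\tilde\psi_s$ and $r_s$. Then $U=\Phi\Psi+U_r$, and
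\[
\int_{\p\Omega}\int_{-\infty}^0\langle|U_r|^2\rangle\le C,\qquad\int_{\p\Omega}\int_{-T}^0\langle|\Psi|^2\rangle\le CT\quad(T\ge1).
\]
In particular, for almost every $x'$,
\begin{equation}\label{eq:growth}
\int_{-\infty}^0\Big(\langle|U_r|^2\rangle+\frac{\langle|\Psi|^2\rangle}{1+t^2}\Big)dt<\infty .
\end{equation}

\emph{Step 1: $U$ solves the cell problem.} For smooth $\Xi$ we have $s\nabla\Xi_s=(\nabla_\nu\Xi)_s+O(s)$, with $\nu=\nu(x')$. Integration by parts shows that $s\nabla u_s$ has the layer limit $\nabla_\nu U$. The divergence theorem, applied to $u_s\overline{\Xi_s}\nabla d$, gives
\[
\int_{\p\Omega}u_s\overline{\Xi_s}\to\int_{\p\Omega}\int_{-\infty}^0\big\langle\nu\cdot(\bar\Xi\nabla_\nu U+U\overline{\nabla_\nu\Xi})\big\rangle=\int_{\p\Omega}\big\langle U(0)\overline{\Xi(0)}\big\rangle .
\]
Since $\|\Xi_s\|_{s,\Omega}=O(s^{1/2})$, we have $F_s(\Xi_s)\to0$. Passing to the limit in $\mathfrak a_s^{\iu}(u_s,\Xi_s)=F_s(\Xi_s)$ gives the cell problem integrated over $\p\Omega$. Take for $\Xi$ an arbitrary smooth function of $x'$ times a member of a countable $C^1$-dense family of test functions of $(t,y)$. It follows that $U(x',\cdot)$ solves the cell problem for $\nu(x')$, for almost every $x'$.

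\emph{Step 2: $U$ has a tail.} In $\{d<-2s\}$ we have $(\D-\iu)\tilde\psi_s=\varrho_s*J_s^*F_s$, which is bounded in $L^2$. Test with $\Xi_s$, where $\Xi$ is supported in $t<-2$. For almost every $x'$, the Fourier coefficients $\Psi_k(t)$ of $\Psi$, with $k\in\frac13\Lambda^*$, then satisfy
\[
M_\nu\Psi_k'+\iu M_k\Psi_k=0,\qquad t<-2.
\]
So $\Psi_0$ is a constant $c(x')$. For $k\neq0$, write $k=k_1\nu+k_2\nu^\perp$. We may assume that $\nu(x')$ is irrational, so $k_2\ne0$. The equation is
\[
\Psi_k'=(-\iu k_1+k_2\Sigma)\Psi_k,\qquad\Sigma=-\iu M_\nu^{-1}M_{\nu^\perp},
\]
where $\Sigma$ is Hermitian and $\Sigma^2=I$. By \eqref{eq:growth}, the components that grow as $t\to-\infty$ are absent. Hence $|\Psi_k(t)|=e^{-|k_2|(t_1-t)}|\Psi_k(t_1)|$ for $t<t_1<-2$. Choose $t_1$ with $\Psi(t_1)\in L^2(\T)^4$. Dominated convergence in $k$ gives $\langle|\Psi(t)-c|^2\rangle\to0$ as $t\to-\infty$. By \eqref{eq:growth} and the boundedness of $\Phi$, the function $U(x',\cdot)$ has the tail $c(x')$. Thus $c(x')\in\mathcal B(\nu(x'))$.

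\emph{Step 3: the tail is the trace of $\psi$.} Let $\theta$ be smooth, with $\theta=1$ for $t\le-4$ and $\theta=0$ for $t\ge-3$. For $\phi\in C^\infty(\overline\Omega)^4$,
\[
\big(\D\tilde\psi_s,\theta(d/s)\phi\big)-\big(\tilde\psi_s,\theta(d/s)\D\phi\big)=\frac{\iu}{s}\int_\Omega\theta'(d/s)\,\phi^*M_{\nabla d}\,\tilde\psi_s .
\]
The left side tends to $(\D\psi,\phi)-(\psi,\D\phi)$. The right side tends to $-\iu\int_{\p\Omega}\phi^*M_\nu c$. Comparison with \eqref{eq:green} gives $\psi=c$ on $\p\Omega$.
\end{proof}

Every $f\in L^2(\Omega)^4$ occurs in Proposition \ref{prop:compact}: take $F_s=m_sJ_sf$ and use \eqref{eq:mean}. This also gives the existence of solutions of the cell problem with non-zero tails.

\begin{lemma}\label{lem:zeta}
For every irrational $\nu$ there is a unique $\zeta(\nu)\in\C$ such that $\mathcal B(\nu)$ is the set of $\psi\in\C^4$ with
\begin{equation}\label{eq:bc}
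\psi_2=\zeta(\nu)\,\nu\,\psi_1,\qquad\psi_4=-\zeta(\nu)\,\bar\nu\,\psi_3 .
\end{equation}
All values of $\zeta$ lie in one compact subset of $\{\Re\zeta>0\}$.
\end{lemma}
\begin{proof}
Choose a smooth convex domain whose boundary contains a segment with normal $\nu$ and is strictly convex elsewhere. It satisfies Assumption \ref{as:dom}. Let $\phi=e^{x_1/v}(1,1,0,0)^T$, so that $(\D+\iu)\phi=0$. Let $f=\theta\phi$, where $\theta\ge0$ is a non-zero bump function supported in a closed disc inside the domain. Let $\psi$ be given by Proposition \ref{prop:compact}.

If $\mathcal B^+(\nu)=0$, then $\psi^+$ vanishes on the segment. By unique continuation it vanishes outside the disc. Then $0<(f,\phi)=(\psi,(\D+\iu)\phi)=0$, which is absurd. So $\mathcal B^+(\nu)\ne0$. In the same way, $\mathcal B^-(\nu)\ne0$.

The matrices $M_\nu^\pm$ are indefinite and have zero diagonal. By Lemma \ref{lem:cell}, each $\mathcal B^\pm(\nu)$ is therefore a line on which the first coordinate does not vanish identically. Writing $\mathcal B^+(\nu)=\C\,(1,\zeta\nu)$, we get $2v\Re\zeta\ge\epsilon_0(1+|\zeta|^2)$, which gives the compactness. The second identity of Lemma \ref{lem:cell} reads $\zeta c_3+\nu c_4=0$ for $(c_3,c_4)\in\mathcal B^-(\nu)$.
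\end{proof}

\subsection{The homogenized problem}

Let $\D_\zeta$ be the operator $\D$ acting on those $\psi\in\mathcal E$ whose traces satisfy \eqref{eq:bc} almost everywhere on $\p\Omega$. Put $R_0(z)=(\D_\zeta-z)^{-1}$. We can now state the homogenization result.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{as:cone} and \ref{as:dom} hold.
\begin{itemize}
\item[(i)] The operator $\D_\zeta$ has compact resolvent, and its spectrum lies in $\{\Im z<0\}$. The function $\zeta\circ\nu$ is measurable on $\p\Omega$.
\item[(ii)] Let $Z$ be a compact subset of the resolvent set of $\D_\zeta$, for instance a bounded closed real interval. For small $s$, the resolvent $R_s(z)$ exists for all $z\in Z$, and
\[
\sup_{z\in Z}\big\|R_s(z)-J_sR_0(z)J_s^*\big\|_{\Hs'\to\Hs}\to0\quad\text{as }s\to0 .
\]
\item[(iii)] Let a circle avoid the spectrum of $\D_\zeta$. For small $s$, it encloses as many resonances of \eqref{eq:bvp} as eigenvalues of $\D_\zeta$, counted with algebraic multiplicity.
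\end{itemize}
\end{theorem}
\begin{proof}
(i) By \eqref{eq:green} and Lemma \ref{lem:cell},
\begin{equation}\label{eq:diss}
-2\Im(\D_\zeta\psi,\psi)=\int_{\p\Omega}\psi^*M_\nu\psi\ge\epsilon_0\|\psi\|_\p^2 .
\end{equation}
So $\D_\zeta-\iu$ is injective. By Proposition \ref{prop:compact} it is onto, and its inverse is bounded into $H^{1/4}(\Omega)^4$, hence compact. An eigenfunction with $\Im z\ge0$ has zero trace by \eqref{eq:diss}, and so it vanishes by unique continuation.

For the measurability, let $\psi=R_0(0)f$, where $f$ is supported in a closed disc in $\Omega$ and $\int f^+\ne0$. Outside the disc, $\psi_1$ is holomorphic. If it vanished identically there, then $\psi^+$ would have zero trace, and \eqref{eq:green} with constant $\phi$ would give $\int f^+=0$. By the Luzin--Privalov uniqueness theorem, the trace of $\psi_1$ is therefore non-zero almost everywhere. Thus $\zeta\circ\nu=\psi_2/(\nu\psi_1)$ is measurable.

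(ii) Let $s\to0$ and $z_s\to z$ in $Z$. Let $\mathfrak a_s^{z_s}(u_s,\cdot)=F_s$, with $u_s$ bounded in $\Hs$ and $F_s$ bounded in $\Hs'$. Then
\[
u_s=R_s(\iu)\big(F_s+(z_s-\iu)m_su_s\big).
\]
By Proposition \ref{prop:compact}, along a subsequence we have $J_s^*F_s\rightharpoonup f$ and $u_s-J_s\psi\to0$ in $\Hs$, with $\psi$ in the domain of $\D_\zeta$. By \eqref{eq:mean}, $J_s^*m_su_s\rightharpoonup\psi$. Hence $\psi=R_0(z)f$.

If $F_s\to0$, this forces $u_s\to0$. So there is no such sequence with $\|u_s\|_{s,\Omega}=1$ and $F_s\to0$. By the Fredholm alternative, $R_s(z)$ exists and is uniformly bounded on $Z$ for small $s$.

For any bounded $F_s$, the argument then applies to $u_s=R_s(z_s)F_s$. Compactness of the resolvent gives $R_0(z_s)J_s^*F_s\to R_0(z)f=\psi$ strongly. Thus every such sequence has a subsequence along which $(R_s(z_s)-J_sR_0(z_s)J_s^*)F_s\to0$. This proves (ii).

(iii) Let $\Pi_s$ and $\Pi$ be the Riesz projections obtained by integrating $R_s(z)m_s$ and $R_0(z)$ over the circle. By (ii), $\Pi_s-J_s\Pi J_s^*m_s\to0$ in norm on $L^2(\Omega)$. By \eqref{eq:mean}, the map $B_s=\Pi J_s^*m_sJ_s$ on the finite-dimensional range of $\Pi$ tends to the identity. So $J_sB_s^{-1}\Pi J_s^*m_s$ is a projection with the same rank as $\Pi$, and its distance to $\Pi_s$ tends to zero. Projections at distance less than $1$ have equal rank.
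\end{proof}

\begin{remark}
Away from sources, $\psi_1$ solves $\Delta\psi_1+(z/v)^2\psi_1=0$, which is the near-zero index equation found in \cite{AHY}. Theorem \ref{thm:main} supplies its boundary condition, namely the oblique condition $v(\p_\nu+\iu\p_{\nu^\perp})\psi_1=\iu z\zeta\psi_1$ with $\nu^\perp=\iu\nu$. It also shows that the boundary does not couple the two Dirac points in the limit.
\end{remark}

\section{Transmission through the crystal}\label{sec:trans}

In this section $z$ is real and fixed, Assumptions \ref{as:cone} and \ref{as:dom} hold, and we write $R_s=R_s(z)$ and $R_0=R_0(z)$.

\subsection{Scattering operators}

In \eqref{eq:bvp} with $f=0$, the datum $g$ is the incoming wave. The outgoing wave is
\[
S_sg=s\,a_s\p_\nu u+\iu\eta u=g+2\iu\eta\,\gamma R_s\gamma^*g .
\]
The imaginary part of $\mathfrak a_s^z(u,u)$ shows that $\|S_sg\|_\p=\|g\|_\p$. Let $\Gamma_1,\Gamma_2\subset\p\Omega$ be disjoint closed arcs of positive length, and put $t_s=1_{\Gamma_2}S_s1_{\Gamma_1}$. Denote singular values by $\sigma_n$. The \emph{transmission eigenvalues} are the numbers $\sigma_n(t_s)^2$. Their sum
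\[
\mathcal T_s(z)=\sum_n\sigma_n(t_s)^2
\]
is the \emph{total transmission}, or Landauer conductance. It is the power that reaches $\Gamma_2$ when every channel of $\Gamma_1$ is fed with unit power.

For $\psi\in\mathcal E$, write $\zeta=\zeta\circ\nu$ and $\kappa=(v/(2\Re\zeta))^{1/2}$, and define
\[
\psi^\inn=\kappa\,(\psi_2-\zeta\nu\psi_1,\ \psi_4+\zeta\bar\nu\psi_3),\qquad
\psi^\out=\kappa\,(\psi_2+\bar\zeta\nu\psi_1,\ \psi_4-\bar\zeta\bar\nu\psi_3).
\]
A direct computation gives
\begin{equation}\label{eq:flux}
\phi^*M_\nu\psi=(\phi^\out)^*\psi^\out-(\phi^\inn)^*\psi^\inn .
\end{equation}
Condition \eqref{eq:bc} is $\psi^\inn=0$. The conjugation $\mathcal C$ exchanges $\psi^\inn$ and $\psi^\out$, conjugating them and swapping their two entries.

If $\phi=(0,\phi_2,0,\phi_4)^T$ is smooth, then $\psi=\phi-R_0(\D-z)\phi$ solves $(\D-z)\psi=0$ with $\psi^\inn=\kappa(\phi_2,\phi_4)$. Such data are dense in $L^2(\p\Omega)^2$, and those supported in $\Gamma_j$ are dense in $L^2(\Gamma_j)^2$. By \eqref{eq:green} and \eqref{eq:flux}, the map $\psi^\inn\mapsto\psi^\out$ on solutions extends to an isometry $S_0=S^+\oplus S^-$. Applying $\mathcal C$ shows that $S_0$ is unitary and that $S^-$ is the transpose of $S^+$. We put $t_0=1_{\Gamma_2}S_01_{\Gamma_1}$.

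\subsection{Convergence of the transmission eigenvalues}

\begin{lemma}\label{lem:sv}
The operator $R_s\gamma^*:L^2(\p\Omega)\to\Hs$ satisfies $\sigma_n(R_s\gamma^*)\le Cn^{-1/2}$. Moreover, $R_s\gamma^*=J_sQ+O(s^{1/2})$, where $Q:L^2(\p\Omega)\to H^{1/4}(\Omega)^4$ is linear and bounded uniformly in $s$. The same statements hold for $R_s^*\gamma^*$.
\end{lemma}
\begin{proof}
We have $R_s\gamma^*=(1+(z-\iu)R_sm_s)R_s(\iu)\gamma^*$, so this operator is uniformly bounded. The representation follows from Proposition \ref{prop:stab}, applied to $\gamma^*g+(z-\iu)m_sR_s\gamma^*g$. For the singular values it suffices to treat $R_s(\iu)\gamma^*$ and large $n$. We impose $O(n)$ linear conditions on $g$, and show that then $\|R_s(\iu)\gamma^*g\|_{s,\Omega}\le Cn^{-1/2}\|g\|_\p$.

We use the Poincar\'e and trace inequalities in the following form. On a box $O$ of size $\ell$ in normal coordinates, with $w_O$ the mean of $w$,
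\begin{equation}\label{eq:box}
\|w-w_O\|^2_{L^2(\overline O\cap\Sigma_t)}\le C\ell\,\|\nabla w\|^2_{L^2(O)} .
\end{equation}
If $n\ge1/s$, divide $\p\Omega$ into $O(n)$ arcs of length comparable to $1/n$, and require $g$ to have zero mean on each. By \eqref{eq:box}, $|\gamma^*g(w)|\le C(ns)^{-1/2}\|g\|_\p[w]_s$. If $n<1/s$, impose nothing at this stage. In both cases,
\[
|\gamma^*g(w)|\le N[w]_s,\qquad N=C\min\{1,(ns)^{-1/2}\}\|g\|_\p .
\]

In the proof of Proposition \ref{prop:stab} we have $\psi=(\D-\iu)^{-1}\mu$, with $\mu=J_s^*\tilde F$. By \eqref{eq:Ft} and \eqref{eq:J}, $\mu$ is now supported in $\overline{\N_{2s}}$, and $\|\mu\|\le Cs^{-1/2}N$. Let $\ell=\max\{1/n,s\}$. Divide $\N_{2\ell}$ into $O(n)$ boxes of size $\ell$, and require $\mu$ to have zero mean on each. Integrating \eqref{eq:box} over $|t|<2s$ gives
\[
|(\mu,\phi)|\le C(s\ell)^{1/2}\|\mu\|\,\|\nabla\phi\|\qquad\text{for }\phi\in H^1(\R^2)^4 .
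\]
So $\|\psi\|\le C\|\mu\|_{H^{-1}}\le C\ell^{1/2}N$. By \eqref{eq:dec}, the solution has norm at most $C\ell^{1/2}N\le Cn^{-1/2}\|g\|_\p$. The statements for the adjoint follow by conjugation.
\end{proof}

For real $\chi\in C^\infty(\overline\Omega)$, put $V_\chi=[\D,\chi]=-\iu M_{\nabla\chi}$ and
\[
\mathfrak v_s^\chi(u,w)=\mathfrak a_s^z(\chi u,w)-\mathfrak a_s^z(u,\chi w)=s\int_\Omega a_s\nabla\chi\cdot(u\nabla\bar w-\bar w\nabla u).
\]
This form is uniformly bounded on $\Hs$. As in \eqref{eq:mean}, and by the definition of $M_q$,
\begin{equation}\label{eq:current}
\mathfrak v_s^\chi(J_s\psi,J_s\phi)\to(V_\chi\psi,\phi),
\end{equation}
uniformly for $\psi,\phi$ in compact subsets of $L^2(\Omega)^4$.

\begin{lemma}\label{lem:power}
Let $f\in L^2(\Omega)^4$, $u_s=R_sm_sJ_sf$ and $\psi=R_0f$. For every arc $\Gamma\subset\p\Omega$,
\[
2\eta\int_\Gamma|u_s|^2\to\int_\Gamma|\psi^\out|^2 .
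\]
\end{lemma}
\begin{proof}
By Theorem \ref{thm:main} and \eqref{eq:mean}, $u_s-J_s\psi\to0$ in $\Hs$. Testing the equation with $\chi u_s$ and taking the imaginary part gives
\[
2\eta\int_{\p\Omega}\chi|u_s|^2=\iu\,\mathfrak v_s^\chi(u_s,u_s)-2\Im(m_sJ_sf,\chi u_s).
\]
The right side tends to $\iu(V_\chi\psi,\psi)-2\Im(f,\chi\psi)$. By \eqref{eq:green} and \eqref{eq:flux}, this equals $\int_{\p\Omega}\chi|\psi^\out|^2$. So the positive measures $2\eta|u_s|^2d\sigma$ converge weakly to a measure without atoms, and the claim follows.
\end{proof}

\begin{theorem}\label{thm:trans}
For each real $z$ we have $\sigma_n(t_s)\le C/n$, uniformly for small $s$, and $\sigma_n(t_s)\to\sigma_n(t_0)$ for every $n$. In particular,
\[
\lim_{s\to0}\mathcal T_s(z)=\mathcal T(z):=\sum_n\sigma_n(t_0)^2,\qquad0<\mathcal T(z)<\infty .
\]
\end{theorem}
\begin{proof}
We express the transmission through the current in the interior, in the spirit of \cite{FL}. Choose $\chi$ with $\chi=0$ on $\Gamma_1$ and $\chi=1$ on $\Gamma_2$. Put
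\[
K_1=\sqrt{2\eta}\,R_s\gamma^*1_{\Gamma_1},\qquad K_2=\sqrt{2\eta}\,R_s^*\gamma^*1_{\Gamma_2}.
\]
If $u=K_1g$, then $\mathfrak a_s^z(u,\chi w)=0$ for all $w$, so $\chi u=R_s\mathfrak v_s^\chi(u,\cdot)$. Taking the trace on $\Gamma_2$, we obtain
\begin{equation}\label{eq:ts}
\int_{\p\Omega}(t_sg)\,\bar g'=\iu\,\mathfrak v_s^\chi(K_1g,K_2g').
\end{equation}
By Lemma \ref{lem:sv}, $\sigma_{2n-1}(t_s)\le C\sigma_n(K_1)\sigma_n(K_2)\le C/n$.

The same lemma gives $K_j=J_sQ_{j,s}+O(s^{1/2})$, where all the $Q_{j,s}$ map the unit ball into one compact subset of $L^2(\Omega)^4$. By \eqref{eq:current} and \eqref{eq:ts},
\begin{equation}\label{eq:tsapprox}
\big\|t_s-\iu\,Q_{2,s}^*V_\chi Q_{1,s}\big\|\to0 .
\end{equation}

Define operators $Q_1,Q_2$ by
\[
Q_2^*f=1_{\Gamma_2}(R_0f)^\out,\qquad Q_1^*f=1_{\Gamma_1}(\mathcal CR_0\mathcal Cf)^\inn .
\]
They are bounded by \eqref{eq:diss}. By \eqref{eq:mean} and the compactness just noted, $K_j^*m_sJ_sf=Q_{j,s}^*f+o(1)$. Lemma \ref{lem:power}, applied to $f$ and to $\mathcal Cf$, therefore gives $\|Q_{j,s}^*f\|\to\|Q_j^*f\|$ for $j=1,2$. So $Q_{j,s}Q_{j,s}^*\to Q_jQ_j^*$ weakly. These operators are self-adjoint and map the unit ball into a fixed compact set, so they converge in norm. The same then holds for their square roots.

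By polar decomposition, $Q_{2,s}^*V_\chi Q_{1,s}$ has the same singular values as
\[
(Q_{2,s}Q_{2,s}^*)^{1/2}\,V_\chi\,(Q_{1,s}Q_{1,s}^*)^{1/2}.
\]
Together with \eqref{eq:tsapprox}, this shows that $\sigma_n(t_s)\to\sigma_n(Q_2^*V_\chi Q_1)$.

It remains to identify this operator. Let $\psi\in\mathcal E$ solve $(\D-z)\psi=0$, with $\psi^\inn=h$ supported in $\Gamma_1$. The function $\phi=\mathcal CR_0\mathcal Cf$ satisfies $(\D-z)\phi=f$ and $\phi^\out=0$. So \eqref{eq:green} and \eqref{eq:flux} give $(\psi,f)=-\iu\int_{\p\Omega}(\phi^\inn)^*h$, that is, $\psi=-\iu Q_1h$. Also $(\chi\psi)^\inn=0$, so $\chi\psi=R_0V_\chi\psi$. Hence $t_0h=Q_2^*V_\chi\psi$, and by density $t_0=-\iu Q_2^*V_\chi Q_1$.

The convergence of the sum follows by dominated convergence. If $t_0=0$, then the trace of $\psi$ vanishes on $\Gamma_2$ for every such $h$. Unique continuation gives $\psi=0$, which is impossible for $h\neq0$.
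\end{proof}

\subsection{Conformal invariance at the Dirac frequency}

Let $\Omega$ be simply connected, and let $\varphi$ map it conformally onto the unit disc. Put $\beta=\arg\zeta(\nu(\cdot))$ on $\p\Omega$, so that $\|\beta\|_\infty<\pi/2$. Let $\tilde\beta$ be the boundary value of a harmonic conjugate of the harmonic extension of $\beta$ to $\Omega$.

\begin{theorem}\label{thm:formula}
At the Dirac frequency, the total transmission converges to
\begin{equation}\label{eq:formula}
\mathcal T(0)=\frac2{\pi^2}\int_{\Gamma_2}\int_{\Gamma_1}\cos\beta(x)\cos\beta(y)\cosh\big(\tilde\beta(x)-\tilde\beta(y)\big)\frac{|\varphi'(x)|\,|\varphi'(y)|}{|\varphi(x)-\varphi(y)|^2}\,d\sigma(y)\,d\sigma(x).
\end{equation}
\end{theorem}
\begin{proof}
We compute $S^+$. The substitution
\[
\psi_1\mapsto(\varphi')^{1/2}\,\psi_1\circ\varphi,\qquad\psi_2\mapsto\overline{(\varphi')^{1/2}}\,\psi_2\circ\varphi
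\]
maps solutions on the disc to solutions on $\Omega$. The normal to the disc at $\varphi(x)$ is $\nu\varphi'/|\varphi'|$. So $\psi^\inn$ and $\psi^\out$ transform like $\psi_2$, provided that $\zeta$ is transported by $\varphi$. This transformation is local and unitary on the boundary. We may therefore assume that $\Omega$ is the disc, where $\nu(x)=x$.

We solve the resulting Riemann--Hilbert problem by the classical factorization method. Let $A$ and $B$ be holomorphic in the disc, with real parts the harmonic extensions of $\log|\zeta|$ and $\beta$. Put
\[
\zeta_+=e^{(A+\iu B)/2},\qquad\zeta_-=e^{(\bar A+\iu\bar B)/2}.
\]
On the circle, $\zeta=\zeta_+\zeta_-$ and $|\zeta_\pm|^2=|\zeta|e^{\mp\tilde\beta}$. The functions $e^{\pm A}$ are bounded. The functions $e^{\pm\iu B}$ take values in a sector of opening less than $\pi$ about the positive axis. They are thus dominated by multiples of their positive harmonic real parts, and they lie in the Hardy space $\mathbb H^1$. Hence $\zeta_+^{\pm1}$ and $\bar\zeta_-^{\pm1}$ lie in $\mathbb H^2$.

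Let $\psi^+$ be a solution with incoming datum $h$. Then $\psi_1,\bar\psi_2\in\mathbb H^2$, and
\[
\zeta_-^{-1}\psi_2-\zeta_+\,x\,\psi_1=h/(\kappa\zeta_-)\quad\text{on the circle}.
\]
Both terms on the left are integrable. The first has only non-positive Fourier modes, and the second has only positive ones. Projecting onto the positive modes gives
\[
x\psi_1(x)=-\frac1{2\pi\zeta_+(x)}\int_{|y|=1}\frac{x}{y-x}\,\frac{h(y)}{\kappa(y)\zeta_-(y)}\,d\sigma(y),\qquad|x|<1 .
\]
Away from the support of $h$, the outgoing wave is $2\kappa(\Re\zeta)\,x\psi_1$. So $S^+$ has a kernel between disjoint closed arcs, and
\[
|S^+(x,y)|^2=\frac{\Re\zeta(x)\,\Re\zeta(y)}{\pi^2|\zeta_+(x)|^2|\zeta_-(y)|^2|x-y|^2}=\frac{\cos\beta(x)\cos\beta(y)\,e^{\tilde\beta(x)-\tilde\beta(y)}}{\pi^2|x-y|^2}.
\]
Since $S^-(x,y)=S^+(y,x)$, adding the two Hilbert--Schmidt norms squared gives \eqref{eq:formula}.
\end{proof}

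Formula \eqref{eq:formula} does not change when $\Omega$, $\Gamma_1$, $\Gamma_2$ and $\beta$ are transported by a conformal map. The materials and the constant $\eta$ enter only through $\beta$. Neither the slope $v$ nor the modulus $|\zeta|$ appears.

\begin{corollary}\label{cor:slab}
Consider a strip of thickness $L$ with irrational normals $\pm\nu_0$. Put $\beta_\pm=\arg\zeta(\pm\nu_0)$ and $\Delta=\beta_+-\beta_-$. Let $\Gamma_1,\Gamma_2$ be segments of length $W$ facing each other on its two sides. Let $\Omega_n$ be smooth convex domains which satisfy Assumption \ref{as:dom} and agree with the strip in the disc of radius $n$. Then
\[
\lim_{W\to\infty}\ \lim_{n\to\infty}\ \lim_{s\to0}\ \frac LW\,\mathcal T_s(0)=\frac2\pi\cos\beta_+\cos\beta_-\,\frac{\Delta}{\sin\Delta}\ \le\ \frac2\pi,
\]
where $\Delta/\sin\Delta$ is read as $1$ if $\Delta=0$.
\end{corollary}
\begin{proof}
By Carath\'eodory's kernel theorem and reflection, the normalized Riemann maps of $\Omega_n$ converge to that of the strip, together with their derivatives, locally uniformly up to the flat sides. The harmonic extensions of $\beta$ are uniformly bounded. They converge in the same sense to the affine function equal to $\beta_\pm$ on the two sides.

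The last factor in \eqref{eq:formula} is M\"obius invariant, so in the limit we may compute it with the exponential map of the strip onto a half-plane. If $r$ is the tangential distance between $x$ and $y$, the integrand, including the constant, becomes
\[
\frac{\cos\beta_+\cos\beta_-}{2L^2}\,\frac{\cosh(\Delta r/L)}{\cosh^2(\pi r/2L)} .
\]
Divide the double integral by $W$ and let $W\to\infty$. The formula follows from
\[
\int_\R\frac{\cosh(bt)}{\cosh^2t}\,dt=\frac{\pi b}{\sin(\pi b/2)},\qquad|b|<2 .
\]
The upper bound follows from $\cos\beta_+\cos\beta_-\le\cos^2(\Delta/2)$ and $(\Delta/2)\cot(\Delta/2)\le1$.
\end{proof}

\begin{remark}
Write $\tan\beta_+=\sinh2b$ and $\tan\beta_-=-\sinh2b'$. Half of the constant in Corollary \ref{cor:slab}, which is the share of one cone, then equals
\[
\frac{\arctan\big(\sinh(b+b')/\cosh(b-b')\big)}{\pi\sinh(b+b')\cosh(b-b')}.
\]
This is the coefficient predicted in \cite[Eq.~(5.2)]{SBB}, with the interface parameters now determined by the cell problem. The extreme value $1/\pi$ per cone is the minimal conductivity of graphene computed in \cite{Kat,TTTRB}.
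\end{remark}

\section{Concluding remarks}\label{sec:concl}

We have shown that a finite honeycomb crystal with an impedance boundary is described, near the Dirac frequency, by two Dirac equations and one effective impedance. The description covers fields, resonances and transmission eigenvalues. It makes the low transmittance of such crystals precise: the total transmission does not grow with the number of cells, and at the Dirac frequency it is the conformal invariant \eqref{eq:formula}.

Several questions remain. Our proof gives no rate of convergence. The contrast $\delta$ is fixed as $s\to0$, whereas \cite{AHY} takes $\delta$ proportional to $s^2$. Proposition \ref{prop:bubbles} reduces Assumption \ref{as:cone} to a property of the capacitance matrix, but we have verified that property only for closely spaced discs. Flat sides with rational normal are excluded. Finally, Proposition \ref{prop:stab} needs the boundary to absorb every wave that runs along it. It therefore does not cover closed cavities or radiation into an unbounded lossless liquid, where guided edge waves may occur.

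\begin{thebibliography}{99}\small
\bibitem{AB} A. R. Akhmerov and C. W. J. Beenakker, Boundary conditions for Dirac fermions on a terminated honeycomb lattice, Phys. Rev. B 77 (2008), 085423.
\bibitem{AC1} G. Allaire and C. Conca, Bloch wave homogenization and spectral asymptotic analysis, J. Math. Pures Appl. 77 (1998), 153--208.
\bibitem{AC2} G. Allaire and C. Conca, Boundary layers in the homogenization of a spectral problem in fluid-solid structures, SIAM J. Math. Anal. 29, 343--379.
\bibitem{AW} P. Amenoagbadji and M. I. Weinstein, Continuum honeycomb Schr\"odinger operators with incommensurate line defects, arXiv:2604.16712.
\bibitem{AFHLY} H. Ammari, B. Fitzpatrick, E. O. Hiltunen, H. Lee and S. Yu, Honeycomb-lattice Minnaert bubbles, SIAM J. Math. Anal. 52 (2020); arXiv:1811.03905.
\bibitem{AFJ} H. Ammari, X. Fu and W. Jing, Wave packets propagation in the subwavelength regime near the Dirac point, arXiv:2409.04097.
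\bibitem{AFL} H. Ammari, X. Fu and B. Li, Accidental threefold Dirac points at the origin of the Brillouin zone and wave-packet dynamics, arXiv:2611.29203.
\bibitem{AHY} H. Ammari, E. O. Hiltunen and S. Yu, A high-frequency homogenization approach near the Dirac points in bubbly honeycomb crystals, Arch. Ration. Mech. Anal. 238 (2020); arXiv:1812.06178.
\bibitem{AKMP} S. Armstrong, T. Kuusi, J.-C. Mourrat and C. Prange, Quantitative analysis of boundary layers in periodic homogenization, Arch. Ration. Mech. Anal. 226 (2017).
\bibitem{BS} M. Sh. Birman and T. A. Suslina, Second order periodic differential operators. Threshold properties and homogenization, St. Petersburg Math. J. 15 (2004).
\bibitem{CMM} R. R. Coifman, A. McIntosh and Y. Meyer, L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes, Ann. of Math. 116 (1982), 361--387.
\bibitem{Du} P. L. Duren, \emph{Theory of $H^p$ Spaces}, Academic Press, 1970.
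\bibitem{FLW} C. L. Fefferman, J. P. Lee-Thorp and M. I. Weinstein, Honeycomb Schr\"odinger operators in the strong binding regime, Comm. Pure Appl. Math. 71 (2018).
\bibitem{FW12} C. L. Fefferman and M. I. Weinstein, Honeycomb lattice potentials and Dirac points, J. Amer. Math. Soc. 25 (2012).
\bibitem{FW14} C. L. Fefferman and M. I. Weinstein, Wave packets in honeycomb structures and two-dimensional Dirac equations, Comm. Math. Phys. 326 (2014).
\bibitem{FL} D. S. Fisher and P. A. Lee, Relation between conductivity and transmission matrix, Phys. Rev. B 23 (1981), 6851.
\bibitem{GM} D. G\'erard-Varet and N. Masmoudi, Homogenization and boundary layers, Acta Math. 209 (2012), 133--178.
\bibitem{Kat} M. I. Katsnelson, Zitterbewegung, chirality, and minimal conductivity in graphene, Eur. Phys. J. B 51 (2006), 157.
\bibitem{KG} M. I. Katsnelson and F. Guinea, Transport through evanescent waves in ballistic graphene quantum dots, Phys. Rev. B 78 (2008), 075417.
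\bibitem{Ke} J. B. Keller, Conductivity of a medium containing a dense array of perfectly conducting spheres or cylinders or nonconducting cylinders, J. Appl. Phys. 34 (1963), 991--993.
\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.
\bibitem{Pr} C. Prange, Asymptotic analysis of boundary layer correctors in periodic homogenization, SIAM J. Math. Anal. 45 (2013).
\bibitem{RRW} A. Rycerz, P. Recher and M. Wimmer, Conformal mapping and shot noise in graphene, Phys. Rev. B 80 (2009), 125417.
\bibitem{SBB} R. A. Sepkhanov, Ya. B. Bazaliy and C. W. J. Beenakker, Extremal transmission at the Dirac point of a photonic band structure, Phys. Rev. A 75 (2007), 063813.
\bibitem{TTTRB} J. Tworzyd{\l}o, B. Trauzettel, M. Titov, A. Rycerz and C. W. J. Beenakker, Sub-Poissonian shot noise in graphene, Phys. Rev. Lett. 96 (2006), 246802.
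\end{thebibliography}

\end{document}
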